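\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hecke}{\mathcal{H}}
\newcommand{\Hf}{\mathcal{H}_{\mathrm f}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sm}{\mathsf{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
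\numberwithin{equation}{section}

\title[A Kazhdan--Lusztig basis for the DAHA]{A Kazhdan--Lusztig basis for the\\ double affine Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Kazhdan--Lusztig basis and a bar involution for Cherednik's double affine Hecke algebra of any irreducible reduced root system. Both parameters are generic, and the algebra is neither localized nor completed. The basis is indexed by the double affine Weyl group and depends on an irrational direction in the plane. It contains a Kazhdan--Lusztig basis of every affine Hecke subalgebra in the modular orbit of the standard one. Cherednik's duality and the modular automorphisms carry it to the basis attached to another direction. The main step is to show that the algebra has a canonical form over $\Z[v^{\pm1}]$, cut out by boundedness conditions at $q=0$ and $q=\infty$, and that Cherednik's duality preserves this form. The proof rests on a maximum principle for difference-reflection operators and on a uniqueness argument for traces.
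\end{abstract}

\maketitle

\section{Introduction}

The Hecke algebra of a Coxeter group has two distinguished bases over $\Z[v^{\pm1}]$, the elements $T_w$ and the elements $H_w=T_{w^{-1}}^{-1}$. The bar involution exchanges them. The Kazhdan--Lusztig element $C_w$ of \cite{KL} is the only element such that
\begin{equation}\label{eq:KL}
C_w\in H_w+\sum_y v\Z[v]H_y\qquad\text{and}\qquad C_w\in\sum_y\Z[v^{-1}]T_y .
\end{equation}

Cherednik's double affine Hecke algebra $\HH$ is generated by two affine Hecke algebras $\Hecke_X$ and $\Hecke_Y$, and has a second parameter $q$. It deforms the group algebra of the double affine Weyl group $\mathbb W=(P^\vee\times P)\rtimes W$. This group has no Coxeter structure to supply the ingredients of \eqref{eq:KL}. Davis, Losev and Morton-Ferguson \cite{DLM} recently extended the bar involution of $\Hecke_Y$ to a ring automorphism. Their map is defined on a localization of the algebra, outside types $E_8$, $F_4$, $G_2$, and in general it is not an involution. They suggest a connection with Dolbeault Langlands duality, whose algebraic form is Cherednik's anti-isomorphism $\varphi$ exchanging $X$ and $Y$.

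One wants a bar involution mainly in order to have a Kazhdan--Lusztig basis. Here we construct analogs of all three bases in \eqref{eq:KL} for $\HH$ itself, in every type. The difficulty is that $\Hecke_X$ and $\Hecke_Y$ are only two of infinitely many affine Hecke subalgebras, permuted by the modular automorphisms $\tau_\pm$, and a canonical basis should favor none of them. Our main result, Theorem \ref{Thm:main}, attaches to each angle $\theta$ with irrational tangent a basis $\bB^\theta=\{C_g\}_{g\in\mathbb W}$ of $\HH$ with the following properties.
\begin{itemize}
\item Each $C_g$ is characterized by the analog of \eqref{eq:KL}.
\item $\bB^\theta$ contains a Kazhdan--Lusztig basis of every affine Hecke subalgebra obtained from $\Hecke_Y$ by the modular automorphisms. For $-\pi/2<\theta<0$ it contains the usual ones of both $\Hecke_X$ and $\Hecke_Y$.
\item The maps $\varphi$ and $\tau_\pm$ send $\bB^\theta$ to the basis attached to an explicit new angle.
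\end{itemize}
Some dependence on $\theta$ is forced, see Remark \ref{Rem:theta}. We also obtain a bar involution of $\HH$ which restricts to the usual one on all these subalgebras (Corollary \ref{Cor:bar}).

The construction has two stages. The first one concerns $q$ and involves no choices. Write an element of $\HH$ as a difference-reflection operator $\sum_u h_u(X)\,u$, where $u$ runs over the extended affine Weyl group. Let $\HH^0$ be the set of elements for which each function
\[
h_u\bigl(q^{-u(0)/2}X\bigr)
\]
has finite limits at $q=0$ and at $q=\infty$. We show that $\HH$ is obtained from $\HH^0$ by adjoining $q$ (Theorem \ref{Thm:form}). The two limits split $\HH^0$ into ``standard'' and into ``costandard'' bimodules over the finite Hecke algebra, indexed by $(P^\vee\times P)/W$. These definitions treat $X$ and $Y$ very differently, and the heart of the paper is the proof that $\varphi$ nevertheless preserves all of this structure (Theorem \ref{Thm:duality}). In the second stage, $\theta$ selects a generator in each bimodule, and we solve \eqref{eq:KL}.

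We should say what is not proved. We have no positivity statement. Our bar involution inverts $q$ and is not multiplicative. We also do not claim that the off-diagonal coefficients in the second condition of \eqref{eq:KL} lie in $v^{-1}\Z[v^{-1}]$, as they do for Coxeter groups.

Let us turn to earlier work. At positive level, Muthiah \cite{Mu} and H\'ebert and Philippe \cite{HP} defined double affine $R$-polynomials, and \cite{DLM} defines a bar operation on a completion. Cherednik's algebra is the level zero case, which those constructions do not cover. For the spherical subalgebra, Cautis and Williams \cite{CW} obtained a basis from coherent sheaves. Refining \cite[\S7.9]{BFM}, they conjectured that it is compatible with Langlands duality; see \cite{AS} for the dualities in rank one. We have not compared their basis with ours, and we know of no earlier basis of the full algebra with the properties above.

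Several of our tools have precedents. The residue conditions of Lemma \ref{Lem:GKV} are due to Ginzburg, Kapranov and Vasserot \cite{GKV}. Defining a basis by lattices at $0$ and $\infty$ is Kashiwara's method \cite{Ka}. Our boundedness condition resembles the degree axiom for stable envelopes \cite{Ok}, which Hikita \cite{Hi} used to define canonical bases. Our trace is a double affine version of Opdam's formula \cite{Op}. It is also modeled on the Schur trace of Gaiotto and Teschner \cite{GT}, from which we take the shift to the midpoint $u(0)/2$; see also \cite{Ga,Kl}. Lemma \ref{Lem:decay} is a quantitative form of a convergence lemma used in \cite{CM,BKP}.

The paper is organized as follows. In \S\ref{sec:setup} we recall the algebra and introduce a bifiltration on it. In \S\ref{sec:form} we prove the maximum principle and construct $\HH^0$. The trace is studied in \S\ref{sec:trace} and is used in \S\ref{sec:duality} to prove the duality theorem. The basis and the bar involution are constructed in \S\ref{sec:basis}.

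\section{Setup and Background}\label{sec:setup}

\subsection{Affine roots}
Let $\Phi$ be an irreducible reduced root system spanning a Euclidean space $V$, with rational inner products between roots. Let $P,P^\vee\subset V$ be the weight and coweight lattices, $\alpha_1,\dots,\alpha_n$ the simple roots, $\vartheta$ the highest root, and $W$ the Weyl group, with longest element $w_0$. For $J\subset\{1,\dots,n\}$ let $w_J$ be the longest element of $W_J$, and let $W^J$ be the set of shortest representatives of $W/W_J$. Objects attached to $\Phi^\vee$ carry the superscript $\vee$.

Fix $N$ with $\frac12\langle P,P^\vee\rangle\subset\frac1N\Z$, and set
\[
\A=\Z[v^{\pm1}],\qquad \R=\A[p^{\pm1}],\qquad q=p^N,\qquad\hbar=v-v^{-1}.
\]
\emph{Semilinear} refers to the involution of $\R$ inverting $v$ and $p$. Let $\R[P]$ be the group algebra, with basis $X^\mu$, and let $\mathsf K$ be its fraction field. For $\nu\in P^\vee$ put
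\[
\xi_\nu^\mu=q^{\langle\mu,\nu\rangle/2}X^\mu .
\]

We view an affine root $\beta=\alpha+k\delta$ as the function $\beta(s)=k-\langle\alpha,s\rangle$ on $V$, and write $X^\beta=q^kX^\alpha$. The simple affine roots are $a_0=\delta-\vartheta$ and $a_i=\alpha_i$. They are positive on an open alcove $\mathfrak a$. The group $\tW=P^\vee\rtimes W$ acts on $V$ and on $\mathsf K$, with $t_\nu(s)=s+\nu$ and $t_\nu(X^\mu)=q^{\langle\mu,\nu\rangle}X^\mu$. Let $\Pi$ be its subgroup of elements of length zero, and put $\Inv(u)=\{\beta>0\mid u^{-1}\beta<0\}$. Since $s_\beta z=z+\beta(z)\alpha^\vee$, we have
\begin{equation}\label{eq:reflect}
|s_\beta z|^2-|z|^2=|\alpha^\vee|^2\,\beta(0)\,\beta(z).
\end{equation}
Hence $u'\leqslant u$ in the Bruhat order implies that $u'(0)\in Wu(0)$ or $|u'(0)|<|u(0)|$.

\subsection{The algebra and its symmetries}
We write elements of $\mathsf K\rtimes\tW$ as $h=\sum_u h_uu$. Set
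\[
b(y)=\frac{\hbar y}{1-y},\qquad c(y)=\frac{v^{-1}-vy}{1-y},\qquad c_u=\prod_{\beta\in\Inv(u)}c(X^\beta).
\]

\begin{defi}
The double affine Hecke algebra $\HH$ is the subring of $\mathsf K\rtimes\tW$ generated by $\R[P]$, $\Pi$ and the elements
\[
H_i=b(X^{a_i})+c(X^{a_i})s_i,\qquad 0\leqslant i\leqslant n .
\]
\end{defi}

We recall some facts from \cite[Ch.~3]{Ch} and \cite[Ch.~3--4]{Mac}. The elements $T_i=H_i+\hbar=H_i^{-1}$ satisfy the braid relations. So $T_u$ and $H_u=T_{u^{-1}}^{-1}$ are defined for $u\in\tW$, and $H_u$ equals $c_uu$ plus terms indexed by $u'<u$. The $X^\mu H_u$ form an $\R$-basis of $\HH$. There is a homomorphism $\nu\mapsto Y^\nu$ from $P^\vee$ to $\HH^\times$ with
\[
Y^\nu=H_{t_\nu}\ \text{ for dominant }\nu,\qquad Y^\nu=T_{t_\nu}\ \text{ for antidominant }\nu .
\]
(This is Macdonald's $Y^{-\nu}$.) We have the Bernstein relation
\begin{equation}\label{eq:Bernstein}
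fT_i-T_i\,s_i(f)=\hbar\,\frac{f-s_i(f)}{1-X^{a_i}},\qquad f\in\R[P],
\end{equation}
and for $i\neq0$ the same relation holds with $Y$ and $\alpha_i^\vee$ in place of $X$ and $a_i$. In particular, if $i\ne0$ and $\langle\mu,\alpha_i\rangle>0$, then
\begin{equation}\label{eq:exchange}
X^{s_i\mu}\equiv T_iX^\mu T_i
\end{equation}
modulo terms with shorter weights, and likewise for $Y$. Let $\Hf$ and $\Hecke_J$ be the $\A$-algebras generated by $T_1,\dots,T_n$ and by the $T_i$ with $i\in J$. Let $\Hecke_X$, resp.\ $\Hecke_Y$, be generated by $\Hf$ and the $X^\mu$, resp.\ the $Y^\nu$. The $H_u$ form an $\A$-basis of $\Hecke_Y$.

We need three symmetries. \emph{Cherednik's duality} \cite[(3.5.1), (4.7.6)]{Mac} is the $\R$-linear anti-isomorphism
\[
\varphi:\HH\to\HH^\vee,\qquad X^\mu\mapsto Y^\mu,\quad Y^\nu\mapsto X^\nu,\quad T_i\mapsto T_i\quad(i\neq0).
\]
Next, $\mathsf K\rtimes\tW$ has a semilinear anti-involution $\star$ with $(X^\mu)^\star=X^{-\mu}$ and $(c_uu)^\star=c_{u^{-1}}u^{-1}$. It inverts the $T_u$ and the $Y^\nu$, so it preserves $\HH$ and commutes with $\varphi$. Finally, put $\varkappa=|\vartheta|^2/2$, so that $\varkappa P^\vee\subset P$. Conjugation by a Gaussian gives the automorphism
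\begin{equation}\label{eq:tau}
\tau_+(h)=\sum_u\xi_{u(0)}^{\varkappa u(0)}\,h_u\,u .
\end{equation}
It fixes $\Hecke_X$ pointwise, multiplies elements of $\Pi$ by monomials, and sends $H_0$ to $X^{a_0}T_0$. So it preserves $\HH$. Put $\tau_-=\varphi^{-1}\tau_+^\vee\varphi$. We call the elements of the group generated by $\tau_\pm$ the \emph{modular automorphisms}.

\subsection{Residue conditions}
Let $\cO$ be the ring obtained from $\R[P]$ by inverting all $1-X^\beta$. Let $\cO_\beta$ be obtained by inverting all $1-X^{\beta'}$ with $\beta'\neq\pm\beta$.

\begin{Lem}[{\cite{GKV}}]\label{Lem:GKV}
For $h\in\HH$, $u\in\tW$ and an affine root $\beta$, we have
\begin{enumerate}
\item $(1-X^\beta)h_u\in\cO_\beta$;
\item $h_u+h_{s_\beta u}\in\cO_\beta$;
\item $h_u\in(1-v^2X^\beta)\cO$ if $\beta\in\Inv(u)$.
\end{enumerate}
\end{Lem}
\begin{proof}
These conditions hold for $1$ and are preserved by left multiplication by $\R[P]$ and $\Pi$. Suppose they hold for $h$, and put $h'=T_ih$ and $a=a_i$. Then
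\[
h'_u=\frac{\hbar\,h_u}{1-X^a}+c(X^a)\,s_i(h_{s_iu})=v\,s_i(h_{s_iu})+\hbar\,\frac{h_u-s_i(h_{s_iu})}{1-X^a}.
\]
The first expression gives (3), and also (1) and (2) for $\beta\ne\pm a$. Now $s_i$ acts trivially on $\cO_a/(1-X^a)$. So $f+s_i(f)\in\cO_a$ whenever $(1-X^a)f\in\cO_a$. Together with (2) this shows that $h_u-s_i(h_{s_iu})\in\cO_a$, which gives (1) for $\beta=a$. With $f=h_u+h_{s_iu}\in\cO_a$, we have $h'_u+h'_{s_iu}=vs_i(f)+\hbar(f-s_i(f))/(1-X^a)\in\cO_a$.
\end{proof}

Put $\hat h_u=h_u/c_u$. The ring $\R[P]$ is a unique factorization domain, so the lemma gives:
\begin{equation}\label{eq:poles}
\begin{array}{c}
\text{$\hat h_u$ has a denominator that is a product of distinct factors $1-X^\beta$}\\
\text{with $\beta>0$ and $\beta\notin\Inv(u)$, that is, with $s_\beta u>u$.}
\end{array}
\end{equation}

\subsection{Sectors and the bifiltration}
A \emph{sector} is a double coset $Wt_\nu W$, where we always take $\nu$ antidominant. Let $W_L$ be the stabilizer of $\nu$, and let $m=m_\nu$ be the shortest element of the sector. Then $m(0)=\nu$ and $t_\nu=m\,w_0w_L$ with lengths adding, and $m^{-1}$ sends the $\alpha_i$, $i\in L$, to simple roots of $\Phi$. Hence
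\begin{equation}\label{eq:Ym}
Y^\nu=T_mT_{w_0w_L},\qquad \Hecke_LH_m\subset H_m\Hf .
\end{equation}
Each $u$ in the sector is uniquely $wu'$ with $w\in W^L$ and $u'\in mW$, and the lengths add. Define
\[
Z_{u,\mu}=H_w\,\xi_\nu^\mu\,H_{u'}\qquad(\mu\in P).
\]
Let $\cP_\nu$ be the $\A$-span of the $Z_{u,\mu}$ with $u$ in this sector, and let $\cP_\nu^{r'}$ be the span of those with $|\mu|\leqslant r'$. Let $F_{r,r'}$ be the $\R$-span of the $X^\mu H_u$ with $|u(0)|\leqslant r$ and $|\mu|\leqslant r'$.

\begin{Lem}\label{Lem:Z}
The following claims hold.
\begin{enumerate}
\item The coefficient of $u$ in $Z_{u,\mu}$ is $c_u\,\xi_{u(0)}^{w\mu}$, and the other nonzero coefficients are at elements $u''<u$. If $u''$ is in the sector of $u$, its coefficient is a sum of products of one monomial $\xi_{u''(0)}^{y\mu}$, $y\in W$, and of factors $b(X^\beta)$, $c(X^\beta)$.
\item The $Z_{u,\mu}$ with $|u(0)|\leqslant r$ and $|\mu|\leqslant r'$ form an $\R$-basis of $F_{r,r'}$.
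\item $F_{r,r'}^\star=F_{r,r'}$ and $\varphi(F_{r,r'})=F^\vee_{r',r}$.
\item $\cP_\nu^{r'}$ is an $\Hf$-bimodule.
\end{enumerate}
\end{Lem}
\begin{proof}
For (1), expand along reduced words. A subword of $u'\in mW$ stays in the sector only if it keeps all letters of $m$, and then it sends $0$ to $\nu$.

By \eqref{eq:Bernstein}, $H_uX^\mu$ equals $u(X^\mu)H_u$ plus terms $X^{\mu'}H_{u'}$ with $u'<u$ and $|\mu'|\leqslant|\mu|$. This gives (2) and the first claim in (3). The span of the $H_wY^\nu$ with $w\in W$ and $|\nu|\leqslant r$ is an $\Hf$-bimodule. By \eqref{eq:exchange} it is generated by the $Y^\nu=T_{t_\nu}$ with $\nu$ antidominant, so it is the span of the $H_u$ with $|u(0)|\leqslant r$. Thus $F_{r,r'}$ is spanned by the $X^\mu H_wY^\nu$ with $|\nu|\leqslant r$ and $|\mu|\leqslant r'$, which gives the second claim in (3).

For (4), write $\Hf=\bigoplus_{w\in W^L}H_w\Hecke_L$. Since $\xi_\nu^{\alpha_i}=X^{\alpha_i}$ for $i\in L$, we can move $\Hecke_L$ past $\xi_\nu^\mu$ by \eqref{eq:Bernstein}, and then absorb it by \eqref{eq:Ym}.
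\end{proof}

Let $F'_{r,r'}\subset F_{r,r'}$ be the span of the $Z_{u,\mu}$ with $(|u(0)|,|\mu|)\neq(r,r')$. It is a sum of smaller terms of the bifiltration. Let $\G_{r,r'}\subset F_{r,r'}/F'_{r,r'}$ be the $\A$-span of the remaining $Z_{u,\mu}$.

Let $W$ act diagonally on $\Lambda=P^\vee\times P$. The \emph{bidegree} of the orbit $O$ of $(\nu,\mu)$ is $(|\nu|,|\mu|)$. Taking $\nu$ antidominant, let $\G_O$ be the span of the classes of the $Z_{u,\mu}$ with $u\in Wt_\nu W$ and $(\nu,\mu)\in O$. Then $\G_{r,r'}$ is the direct sum of the $\G_O$ of bidegree $(r,r')$. By the proof of (4) and by \eqref{eq:exchange}, $\G_O$ is an $\Hf$-bimodule, generated by any one of the classes $\xi_\nu^\mu H_m$. It is free of rank $|W|\,|O|$ over $\A$. Comparing ranks gives the following.

\begin{Lem}\label{Lem:count}
Let $M\to\G_O$ be a surjection of $\Hf$-bimodules. Suppose that $M$ is generated by an element $e$ with $\Hecke_Je\subset e\Hf$, where $|W^J|=|O|$. Then $M\cong\G_O$, and the $H_w\,e\,H_{w'}$ with $w\in W^J$ and $w'\in W$ form a basis. \qed
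\end{Lem}

\section{The maximum principle and the form $\HH^0$}\label{sec:form}

In this section we define $\HH^0$ and show that it is a form of $\HH$ compatible with the bifiltration.

\subsection{Orders}
For $s\in V$, grade $\R[P]$ by
\[
\deg_s(q^kX^\mu)=k-\langle\mu,s\rangle,\qquad\deg_sv=0 .
\]
Let $\ord_sf$ be the lowest degree occurring in $f$, and let $\ini_sf$ be the corresponding homogeneous part. Both extend to $\mathsf K$. We have
\begin{equation}\label{eq:ord}
\ord_{us}u(f)=\ord_sf,\qquad\ord_sc(X^\beta)=0,\qquad\ord_sb(X^\beta)=\max(\beta(s),0).
\end{equation}
The function $s\mapsto\ord_sf$ is continuous, and it is concave if $f\in\R[P]$. For $s'$ close to $s$ we have $\ord_{s'}f=\ord_{s'}\ini_sf$.

Reversing the sign of the grading defines $\ord_s^\infty$. Everything in this section has a version at $\infty$, with the same proof.

\begin{defi}
The \emph{center} of $u\in\tW$ is $o_u=u(0)/2$. For $h\in\mathsf K\rtimes\tW$ put
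\[
\ord h=\min_u\ord_{o_u}h_u,\qquad\ord^\infty h=\min_u\ord^\infty_{o_u}h_u .
\]
Set $\cL=\{h\in\HH\mid\ord h\geqslant0\}$, $\cL^\infty=\{h\in\HH\mid\ord^\infty h\geqslant0\}$ and $\HH^0=\cL\cap\cL^\infty$.
\end{defi}

The center of $u$ is the midpoint of $0$ and $u(0)$, so $u^{-1}o_u=o_{u^{-1}}$. It follows that $\ord^\infty h^\star=\ord h$. The monomials of degree $0$ at $o_u$ are the $\xi_{u(0)}^\mu$. By \eqref{eq:ord}, multiplication by $\Hf$ on either side does not lower orders. So $\cL$, $\cL^\infty$ and $\HH^0$ are $\Hf$-bimodules.

\begin{Lem}\label{Lem:local}
Let $h\in\HH$, $s\in V$ and $h_u\ne0$. Suppose that $\ord_sh_{s_\beta u}>\ord_sh_u$ for each positive affine root $\beta$ with $\beta(s)=0$ and $s_\beta u>u$. Then $\ini_s\hat h_u\in\R[P]$.
\end{Lem}
\begin{proof}
The element $\ini_s(1-X^\beta)$ is a unit unless $\beta(s)=0$, in which case it equals $1-X^\beta$. By \eqref{eq:poles}, the denominator of $\ini_s\hat h_u$ can therefore involve only the roots $\beta$ in the statement. For such a root, $\ini_sh_u=\ini_s(h_u+h_{s_\beta u})$ lies in $\cO_\beta$ by Lemma \ref{Lem:GKV}(2). The numerator of $\ini_sc_u$ is prime to $1-X^\beta$. Hence so is the reduced denominator of $\ini_s\hat h_u$.
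\end{proof}

The next proposition is the maximum principle. It says that the size of the coefficients everywhere is controlled by their size at the centers and their growth at infinity.

\begin{Prop}\label{Prop:max}
If $h\in F_{r,r'}$, then for all $u\in\tW$ and $s\in V$ we have
\[
\ord_sh_u\geqslant\ord h-r'|s-o_u| .
\]
\end{Prop}
\begin{proof}
We may assume $h\neq0$. Fix $\rho>r'$ and put $\Psi(u,s)=\ord_sh_u+\rho|s-o_u|$. By \eqref{eq:ord}, $\ord_sh_u\geqslant-r'|s|-C$ for some constant $C$. So $\Psi$ attains a minimum $M$. Among the pairs $(u,s)$ attaining it, choose one with $\ell(u)$ maximal, and then with $|s-o_u|$ minimal.

Let $\beta>0$ satisfy $\beta(s)=0$ and $s_\beta u>u$. Then
\[
\beta(u(0))\geqslant0\geqslant-\beta(0)=\beta(2s).
\]
So the wall of $\beta$ weakly separates $u(0)$ from $2s$, and therefore $|s-o_{s_\beta u}|\leqslant|s-o_u|$. As $\Psi(s_\beta u,s)>M$, we get $\ord_sh_{s_\beta u}>\ord_sh_u$. By Lemma \ref{Lem:local}, the function $s'\mapsto\ord_{s'}h_u=\ord_{s'}\hat h_u$ is concave near $s$.

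Suppose that $s\neq o_u$. On the line through $o_u$ and $s$, the function $\Psi(u,\cdot)$ is then concave near $s$ and has a minimum at $s$. So it is constant near $s$, contrary to the choice of $s$. Thus $s=o_u$ and $M=\ord h$. Now let $\rho$ tend to $r'$.
\end{proof}

\subsection{Leading terms}
Write $h^{[\nu]}$ for the part of $h$ supported on the sector $Wt_\nu W$.

\begin{Lem}\label{Lem:res}
For $h\in\cL$ and antidominant $\nu$, there is a unique $\res_\nu h\in\cP_\nu$ with $\ord\,(h-\res_\nu h)^{[\nu]}>0$. If $h\in F_{r,r'}$, then $\res_\nu h\in\cP_\nu^{r'}$.
\end{Lem}
\begin{proof}
Let $z\in\cP_\nu$ be nonzero, and take a longest $u$ such that some $Z_{u,\mu}$ occurs in it. By Lemma \ref{Lem:Z}(1), $\ord_{o_u}z_u=0$. This proves uniqueness.

Call an element $h\in\HH$ \emph{bounded} if $\ord_sh_u\geqslant-r'|s-o_u|$ for all $s$ and all $u$ in the sector. Elements of $\cL\cap F_{r,r'}$ are bounded by Proposition \ref{Prop:max}, and elements of $\cP_\nu^{r'}$ are bounded by Lemma \ref{Lem:Z}(1).

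Let $h$ be bounded, and let $u$ be a longest element of the sector with $\ord_{o_u}h_u=0$. Suppose that $\beta>0$, $\beta(o_u)=0$ and $s_\beta u>u$. The numbers $\beta(0)$ and $\beta(u(0))$ are nonnegative with sum zero, so both vanish. Hence $s_\beta u$ lies in the same sector and has the same center, and Lemma \ref{Lem:local} applies at $o_u$. So $\ini_{o_u}\hat h_u$ is an $\A$-linear combination of monomials $\xi_{u(0)}^{w\mu}$, where $u=wu'$ as before. Boundedness near $o_u$ forces $|\mu|\leqslant r'$ for each of them.

Subtract from $h$ the same combination of the $Z_{u,\mu}$. The result is bounded, its coefficient at $u$ has positive order, and only coefficients at shorter elements have otherwise changed. The process ends because the sector is finite.
\end{proof}

We obtain a homomorphism of $\Hf$-bimodules
\[
\res:\cL\to\cP:=\bigoplus_\nu\cP_\nu
\]
with kernel $p\cL$, and likewise $\res^\infty:\cL^\infty\to\cP$.

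\begin{Thm}\label{Thm:form}
We have the following.
\begin{enumerate}
\item $\HH^0$ has an $\A$-basis of elements $\widetilde Z_{u,\mu}$ such that $\widetilde Z_{u,\mu}-Z_{u,\mu}$ is an $\R$-linear combination of the $Z_{u',\mu'}$ with $|u'(0)|<|u(0)|$ and $|\mu'|\leqslant|\mu|$.
\item $\HH=\R\otimes_\A\HH^0$, $\cL=\A[p]\otimes_\A\HH^0$ and $\cL^\infty=\A[p^{-1}]\otimes_\A\HH^0$.
\item The maps $\res,\res^\infty:\HH^0\to\cP$ are isomorphisms, and each of them takes $\HH^0\cap F_{r,r'}$ onto $\bigoplus_{|\nu|\leqslant r}\cP_\nu^{r'}$.
\end{enumerate}
\end{Thm}
\begin{proof}
We construct $\widetilde Z_{u,\mu}\in\HH^0$ by induction on $|u(0)|$. By Lemma \ref{Lem:res}, the elements already constructed satisfy
\begin{equation}\label{eq:unitri}
\res\widetilde Z_{u,\mu},\ \res^\infty\widetilde Z_{u,\mu}\ \in\ Z_{u,\mu}+\bigoplus_{|\nu|<|u(0)|}\cP_\nu^{|\mu|}.
\end{equation}
Let $E$ be the $\A$-span of the $\widetilde Z_{u',\mu'}$ with $|u'(0)|<|u(0)|$ and $|\mu'|\leqslant|\mu|$. By \eqref{eq:unitri}, both $\res$ and $\res^\infty$ map $E$ onto $\bigoplus_{|\nu|<|u(0)|}\cP_\nu^{|\mu|}$.

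Start with $z=Z_{u,\mu}$. Its part in the sector of $u$ has order $0$. If $\ord z=-k/N<0$, then Lemma \ref{Lem:res} gives $\res(p^kz)=\res(y)$ for some $y\in E$, and we replace $z$ by $z-p^{-k}y$. This raises the order, so after finitely many steps $z\in\cL$. Then do the same at $\infty$. There we subtract elements $p^ky$ with $k>0$, so $z$ stays in $\cL$. The result is $\widetilde Z_{u,\mu}$.

The $\widetilde Z_{u,\mu}$ form an $\R$-basis of $\HH$ compatible with the bifiltration. By \eqref{eq:unitri}, $\res$ and $\res^\infty$ are bijective on their $\A$-span. So if $h=\sum p^ky_k$ with $y_k$ in this span, then $N\ord h$ is the least $k$ with $y_k\neq0$, and $-N\ord^\infty h$ is the greatest. All claims follow.
\end{proof}

In particular, $\HH^0\cap F_{r,r'}$ has image $\G_{r,r'}$ in $F_{r,r'}/F'_{r,r'}$. By \eqref{eq:unitri}, an element of $\HH^0\cap F_{r,r'}$ has the same image there as its $\res$ and its $\res^\infty$.

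\begin{defi}\label{defi:standard}
Let $O\subset\Lambda$ be an orbit. Choose $(\nu,\mu_\pm)\in O$ with $\nu$ antidominant, $\mu_+$ dominant for $W_L$, and $\mu_-$ antidominant for $W_L$. The \emph{standard} and \emph{costandard} sub-bimodules of $\HH^0$ are
\[
\Delta_O=\HH^0\cap\res^{-1}\bigl(\Hf\,\xi_\nu^{\mu_+}H_m\,\Hf\bigr),\qquad
\nabla_O=\HH^0\cap(\res^\infty)^{-1}\bigl(\Hf\,\xi_\nu^{\mu_-}H_m\,\Hf\bigr).
\]
\end{defi}

The stabilizers of $(\nu,\mu_\pm)$ are standard parabolic subgroups. So by Lemma \ref{Lem:count}, both bimodules project isomorphically onto $\G_O$. Let
\[
\iota_!:\G_O\to\Delta_O,\qquad\iota_*:\G_O\to\nabla_O
\]
be the inverse maps. It follows that $\HH^0=\bigoplus_O\Delta_O=\bigoplus_O\nabla_O$.

The generator $h=\iota_!(\xi_\nu^{\mu_+}H_m)$ of $\Delta_O$ is the unique element of $\HH^0$ with
\begin{equation}\label{eq:generator}
\ord\,(h-\xi_\nu^{\mu_+}c_m\,m)>0,
\end{equation}
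and similarly for $\nabla_O$. Apply $\star$ to \eqref{eq:generator}. The element $m^{-1}$ is shortest in its sector, and its linear part takes the simple roots of $W_L$ to simple roots, while $\star$ changes the sign of $\mu_+$. Therefore
\begin{equation}\label{eq:starDelta}
\Delta_O^\star=\nabla_{-O}.
\end{equation}

\section{The trace}\label{sec:trace}

The goal of this section is to construct a trace on $\HH$ that detects $\cL$ and the $\Delta_O$, and to show that it is invariant under $\varphi$ up to a unit.

\subsection{Definition and orthogonality}
For $s\in V$, let $\cT_s$ be the ring of formal series in the monomials $p^kX^\mu$, with coefficients in $\A$, that have finitely many terms of degree $\deg_s$ below any bound. It is a domain. Let $\CT:\cT_s\to\A(\!(p)\!)$ take the coefficient of $X^0$. Then $\ord\CT(f)\geqslant\ord_sf$, where $\ord q=1$. Put
\[
d(y)=\frac1{c(y)c(y^{-1})}=\frac{(1-y)^2}{(1-v^2y)(1-v^{-2}y)},\qquad
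\Omega_u=\prod_{\beta>0,\ \beta\notin\Inv(u)}d(X^\beta).
\]
Let $U_u\subset V$ be the set on which all roots in this product are positive. It is convex and contains $\mathfrak a$ and $u\mathfrak a$, so its closure contains $o_u$. For $s\in U_u$, the product $\Omega_u$ is a unit of $\cT_s$ of order $0$, and as a formal series it does not depend on $s$. Define
\[
\Tr(h)=\CT(h_1\Omega_1)\in\A(\!(p)\!),
\]
expanding at any point of $\mathfrak a$. Note that $\Tr(1)\in1+p\A[[p]]$.

\begin{Lem}\label{Lem:trace}
We have $\Tr(hh')=\Tr(h'h)$. Moreover, $\Tr(hh')$ is a sum of terms indexed by $u\in\tW$, and for every $s\in\overline{U_u}$ the term indexed by $u$ has order at least
\[
\ord_sh_u+\ord_{u^{-1}s}h'_{u^{-1}} .
\]
In particular, $\ord\Tr(hh')\geqslant\ord h+\ord h'$.
\end{Lem}
\begin{proof}
Since $c_u\,u(c_{u^{-1}})=\prod_{\beta\in\Inv(u)}d(X^\beta)^{-1}$, we have
\[
\Tr(hh')=\sum_u\CT\bigl(\hat h_u\;u(\hat h'_{u^{-1}})\;\Omega_u\bigr).
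\]
By \eqref{eq:poles}, each factor has the same expansion at all points of $U_u$. This gives the estimate on $U_u$, and by continuity on its closure. The last claim is the case $s=o_u$. Applying $u^{-1}$ preserves $\CT$ and takes $\Omega_u,U_u$ to $\Omega_{u^{-1}},U_{u^{-1}}$. This turns the sum into the one for $\Tr(h'h)$.
\end{proof}

So $(h,h')=\Tr(hh')\bmod p$ is a symmetric $\A$-valued form on $\cL$.

\begin{Lem}\label{Lem:orth}
Let $F=F_{r,r'}$ and $F'=F'_{r,r'}$. The form is nondegenerate on $\HH^0\cap F'$. The orthogonal complement of $\HH^0\cap F'$ in $\HH^0\cap F$ is the sum of the $\Delta_O$ of bidegree $(r,r')$.
\end{Lem}
\begin{proof}
Consider the basis of $\HH^0\cap F'$ mapped by $\res$ to the $Z_{u,\mu}$, and specialize $v=1$. This does not lower orders. We get $b=0$ and $c=d=1$, and the basis becomes, modulo $p$, a set of monomials $\xi_{u(0)}^\mu u$ stable under inversion. So the Gram matrix specializes to a permutation matrix, and its determinant is nonzero.

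We know that $\HH^0\cap F$ is the direct sum of $\HH^0\cap F'$ and these $\Delta_O$. It remains to show that $(\Delta_O,\HH^0\cap F')=0$. By the trace property, it is enough to pair with the generator $h$ in \eqref{eq:generator}. By Theorem \ref{Thm:form}(1), we may assume that $h'\in\HH^0$ lies in $F_{r'',r'}$ with $r''<r$, or in $F_{r,r''}$ with $r''<r'$.

In Lemma \ref{Lem:trace}, all terms with $u\ne m$ have positive order. In the first case $h'_{m^{-1}}=0$ and we are done. In the second case take $s=o_m-\epsilon\mu_+$ with $\epsilon>0$ small. The roots defining $U_m$ that vanish at $o_m$ are the positive roots of $W_L$, so $s\in\overline{U_m}$. By \eqref{eq:generator}, $\ord_sh_m=\epsilon|\mu_+|^2=\epsilon r'^2$. By Proposition \ref{Prop:max}, $\ord_{m^{-1}s}h'_{m^{-1}}\geqslant-\epsilon r'r''$. The sum is positive.
\end{proof}

\subsection{Invariance under duality}
For $\nu\in V$, let $\|\nu\|$ be the maximum of $\langle\nu,\eta\rangle$ over dominant $\eta$ with $|\eta|\leqslant1$.

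\begin{Lem}\label{Lem:decay}
There is $\epsilon>0$ such that, for each $h\in\HH$, the quantity $\ord\Tr(Y^\nu h)-\epsilon\|\nu\|$ is bounded below as $\nu$ runs over $P^\vee$.
\end{Lem}
\begin{proof}
Fix $s\in\mathfrak a$. We first find $\epsilon>0$ such that for all $y,u\in\tW$,
\begin{equation}\label{eq:decay}
\ord_s(H_y)_u\geqslant\epsilon\bigl(|y(0)|-|u(0)|\bigr).
\end{equation}
Let $y=s_{i_1}\cdots s_{i_l}\sigma$ be reduced, with $\sigma\in\Pi$. The terms of $(H_y)_u$ correspond to subwords with product $u$. Fix one, let $D$ be the set of omitted positions, and let $y_k$ be the product of the retained letters among the first $k$. Put $\beta_k=y_{k-1}a_{i_k}$. By \eqref{eq:ord}, the term has order $\sum_{k\in D}\max(\beta_k(s),0)$. Since $|\langle\alpha,s\rangle|<1$ for all roots $\alpha$, this is at least a fixed positive multiple of
\[
\Sigma=\sum_{k\in D}\max(\beta_k(0),0).
\]
Put $z_k=y_ks_{i_{k+1}}\cdots s_{i_l}\sigma(0)$, so that $z_0=y(0)$ and $z_l=u(0)$. For $k\notin D$ we have $z_{k-1}=z_k$. For $k\in D$ we have $z_{k-1}=s_{\beta_k}z_k$ and $\beta_k(z_k)=\gamma_k(0)$, where $\gamma_k=\sigma^{-1}s_{i_l}\cdots s_{i_{k+1}}a_{i_k}\in\Inv(y^{-1})$. The root $\gamma_k$ is nonnegative at $0$ and nonpositive at $y^{-1}(0)$. So $0\leqslant\beta_k(z_k)\leqslant|\vartheta|\,|y(0)|$. Summing \eqref{eq:reflect} gives
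\[
|y(0)|^2-|u(0)|^2\leqslant C\,|y(0)|\,\Sigma,
\]
with $C$ depending only on $\Phi$. This implies \eqref{eq:decay}.

Now let $\eta\in P^\vee$ be regular dominant. For large $k$ we have $Y^\nu=H_{t_{\nu+k\eta}}T_{t_{-k\eta}}$. The coefficients of the second factor have nonnegative order at every point, and are indexed by elements $u_2$ with $|u_2^{-1}(0)|\leqslant k|\eta|$. Applying \eqref{eq:decay} to $uu_2^{-1}$, we get
\[
\ord_s(Y^\nu)_u\geqslant\epsilon\bigl(|\nu+k\eta|-k|\eta|-|u(0)|\bigr).
\]
Let $k\to\infty$ and then vary $\eta$. As $\ord_s(Y^\nu)_u\geqslant0$ in any case, we obtain $\ord_s(Y^\nu)_u\geqslant\epsilon(\|\nu\|-|u(0)|)$. For fixed $h$, only finitely many $u$ contribute to $(Y^\nu h)_1$, and the lemma follows.
\end{proof}

\begin{Prop}\label{Prop:trace}
We have $\Tr^\vee\circ\,\varphi=\psi\Tr$ for some $\psi\in1+p\A[[p]]$.
\end{Prop}
\begin{proof}
The functional $\phi=\Tr^\vee\circ\,\varphi$ is a trace on $\HH$. Apply Lemma \ref{Lem:decay} to $\HH^\vee$, and take $s\in\mathfrak a$ with $|s|<\epsilon$. The vector $-s$ is regular dominant. So $\epsilon\|\mu\|+\langle\mu,s\rangle$ is positive for all $\mu\neq0$: this is clear if $\|\mu\|>0$, and otherwise $\mu$ is a nonpositive combination of simple roots. By homogeneity it tends to infinity with $\mu$. Hence, for each $h$, the series
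\[
\omega_h=\sum_\mu\phi(X^\mu h)X^{-\mu}
\]
lies in $\cT_s$. For $f\in\R[P]$ we have $\phi(fh)=\CT(f\omega_h)$ and $\omega_{fh}=\omega_{hf}=f\omega_h$.

Given $u\neq1$, choose $f$ with $u(f)\neq f$. The operator $h\mapsto hf-u(f)h$ kills $h_u$, does not enlarge the support, and multiplies both $h_1$ and $\omega_h$ by $f-u(f)$. A product of such operators takes $h$ into $\R[P]$. Since $\cT_s$ is a domain, it follows that $\omega_h=h_1\omega_1$. Thus
\[
\phi(h)=\CT(h_1\psi\,\Omega_1),\qquad\text{where }\psi=\omega_1/\Omega_1\in\cT_s .
\]

Let $0\leqslant i\leqslant n$ and $h=fH_i$. Then $(H_ih-hH_i)_1=(s_i(f)-f)/d(X^{a_i})$. So $\CT\bigl((s_i(f)-f)\,\psi\,\Omega_{s_i}\bigr)=0$ for all $f$, which means that the formal series $\psi\,\Omega_{s_i}$ is $s_i$-invariant. Therefore it lies in the ring $\cT_s\cap\cT_{s_is}$, of which $\Omega_{s_i}$ is an $s_i$-invariant unit. So $\psi$ is $s_i$-invariant for all $i$. In particular $\psi$ is invariant under $t_\nu$ for all $\nu$ in the coroot lattice, so it involves no $X^\mu$ with $\mu\neq0$. Finally, $\psi=\Tr^\vee(1)/\Tr(1)$.
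\end{proof}

\section{Cherednik's duality}\label{sec:duality}

We first compute the action of $\varphi$ and $\tau_+$ on the bimodules $\G_O$. We then lift the answer to $\HH^0$ using the trace.

\subsection{Generators attached to a direction}
Call $\theta\in\mathbb R$ \emph{generic} if $\tan\theta$ is finite and irrational. For $\gamma=(\nu,\mu)\in\Lambda$ put
\[
\gamma(\theta)=\nu\cos\theta+\mu\sin\theta\in V,\qquad\gamma^\top=(\mu,\nu)\in\Lambda^\vee,\qquad\tau_+\gamma=(\nu,\mu+\varkappa\nu).
\]
Fix an orbit $O$. For generic $\theta$, the elements $\gamma$ and $\gamma(\theta)$ have the same stabilizer. So there is a unique $\gamma^\theta\in O$ such that $\gamma^\theta(\theta)$ is antidominant, and its stabilizer is a standard parabolic subgroup $W_{J(\theta)}$.

For generic $\theta<\theta'\leqslant\theta+\pi$, let $w(\theta',\theta)$ be the shortest element of $W$ taking $\gamma^\theta$ to $\gamma^{\theta'}$. It takes the simple roots of $J(\theta)$ to those of $J(\theta')$. The positive roots that it makes negative are those positive on $\gamma^\theta(\theta')$. A root that does not vanish on $\gamma$ changes sign on $\gamma(\theta)$ exactly once in each half-turn. Hence, for $\theta<\theta'<\theta''\leqslant\theta+\pi$,
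\begin{equation}\label{eq:gallery}
w(\theta'',\theta)=w(\theta'',\theta')\,w(\theta',\theta)\quad\text{with lengths adding.}
\end{equation}
Also $w(\theta+\pi,\theta)=w_0w_{J(\theta)}$.

\begin{Lem}\label{Lem:e}
There is a unique family of elements $e_O^\theta\in\G_O$, indexed by generic $\theta$, such that
\begin{enumerate}
\item if $0<\theta<\pi/2$ and $\gamma^\theta=(\nu,\mu)$, then $e_O^\theta$ is the class of $q^{\langle\mu,\nu\rangle/2}X^\mu Y^\nu$;
\item if $\theta<\theta'\leqslant\theta+\pi$, then $e_O^{\theta'}=T_w\,e_O^\theta\,T_w^{-1}$ for $w=w(\theta',\theta)$.
\end{enumerate}
Each $e_O^\theta$ generates $\G_O$ and commutes with $\Hecke_{J(\theta)}$. Moreover, $\varphi(e_O^\theta)=e_{O^\top}^{\pi/2-\theta}$, so that $\varphi(\G_O)=\G^\vee_{O^\top}$.
\end{Lem}
\begin{proof}
Let $0<\theta<\theta'<\pi/2$, and apply a reduced word for $w(\theta',\theta)$ to $\gamma^\theta$ one letter at a time. When $s_i$ is applied, the current pair $\gamma=(\nu,\mu)$ satisfies $\langle\alpha_i,\gamma(\theta)\rangle<0<\langle\alpha_i,\gamma(\theta')\rangle$. So $\langle\alpha_i,\nu\rangle<0<\langle\alpha_i,\mu\rangle$, and \eqref{eq:exchange} gives
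\[
X^{s_i\mu}Y^{s_i\nu}\equiv T_iX^\mu T_i\cdot T_i^{-1}Y^\nu T_i^{-1}=T_i\,X^\mu Y^\nu\,T_i^{-1}
\]
modulo $F'_{|\nu|,|\mu|}$. So the classes in (1) satisfy (2). By \eqref{eq:gallery}, they extend uniquely to all generic $\theta$.

For small $\theta>0$, the coweight $\nu$ is antidominant and $\mu=\mu_-$. By \eqref{eq:Ym},
\begin{equation}\label{eq:e0}
e_O^\theta=\xi_\nu^{\mu_-}H_mT_{w_0w_L}.
\end{equation}
This lies in $\G_O$ and generates it. The classes in (1) commute with $\Hecke_{J(\theta)}$, and (2) propagates both properties to all $\theta$.

Finally, $\gamma^\top(\pi/2-\theta)=\gamma(\theta)$, and $\varphi(X^\mu Y^\nu)=X^\nu Y^\mu$. So the last claim holds for $0<\theta<\pi/2$. It then holds for all $\theta$, because $\varphi$ turns conjugation by $T_w$ into conjugation by $T_{w^{-1}}^{-1}$, which is rule (2) with the direction reversed.
\end{proof}

Define $\tau_+\theta$ by $\cot(\tau_+\theta)=\cot\theta-\varkappa$, with $\tau_+\theta$ and $\theta$ in the same component of $\mathbb R\setminus\pi\Z$. Then $(\tau_+\gamma)(\tau_+\theta)$ is a positive multiple of $\gamma(\theta)$.

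\subsection{The duality theorem}

\begin{Thm}\label{Thm:duality}
We have the following.
\begin{enumerate}
\item $\varphi(\HH^0)=(\HH^\vee)^0$, and $\HH^0$ is stable under all modular automorphisms.
\item For $\iota\in\{\iota_!,\iota_*\}$, every orbit $O$ and every generic $\theta$,
\[
\varphi\bigl(\iota\,e_O^\theta\bigr)=\iota\,e_{O^\top}^{\pi/2-\theta},\qquad\tau_+\bigl(\iota\,e_O^\theta\bigr)=\iota\,e_{\tau_+O}^{\tau_+\theta}.
\]
In particular, $\varphi$ and $\tau_\pm$ permute the standard bimodules, and they permute the costandard bimodules.
\end{enumerate}
\end{Thm}
\begin{proof}
Put $\cL'=\varphi^{-1}(\cL^\vee)$. We show that $\cL\cap F=\cL'\cap F$ for $F=F_{r,r'}$, by induction on the bidegree. Let $F'=F'_{r,r'}$. By Theorem \ref{Thm:form} for $\HH$ and $\HH^\vee$, the intersections of $\cL$ and $\cL'$ with $F'$ are the sums of their intersections with smaller terms of the bifiltration. So $\cL\cap F'=\cL'\cap F'$. By Lemma \ref{Lem:e}, both $\cL\cap F$ and $\cL'\cap F$ have image $\A[p]\,\G_{r,r'}$ in $F/F'$.

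Thus any $h\in\cL'\cap F$ can be written as $y+z$ with $y\in\cL\cap F$ and $z\in F'$. Let $h'\in\HH^0\cap F'\subset\cL\cap\cL'$. Then $\Tr(yh')\in\A[[p]]$ by Lemma \ref{Lem:trace}. Also $\Tr(hh')\in\A[[p]]$, by the same lemma for $\HH^\vee$ and Proposition \ref{Prop:trace}. So $\Tr(zh')\in\A[[p]]$. If $z$ had negative order, its leading coefficient would be a nonzero element of $\HH^0\cap F'$ orthogonal to all such $h'$. This contradicts Lemma \ref{Lem:orth}. Hence $h\in\cL$. The opposite inclusion follows by symmetry.

So $\varphi(\cL)=\cL^\vee$. Applying $\star$ gives the same for $\cL^\infty$, and therefore for $\HH^0$. By Proposition \ref{Prop:trace}, $\varphi$ preserves the form $(\ ,\ )$. By Lemma \ref{Lem:orth}, it takes the sum of the $\Delta_O$ of bidegree $(r,r')$ to the corresponding sum for $\HH^\vee$. By \eqref{eq:starDelta}, the same holds for the $\nabla_O$. So $\varphi$ commutes with $\iota_!$ and $\iota_*$, and the first formula in (2) follows from Lemma \ref{Lem:e}.

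We turn to $\tau_+$. By \eqref{eq:tau}, it multiplies each $h_u$ by a monomial of degree $0$ at $o_u$, so it preserves $\HH^0$. The same then holds for $\tau_-$, which proves (1). The element $\xi_\nu^{\varkappa\nu}$ commutes with $\Hecke_L$. Hence the substitution $Z_{u,\mu}\mapsto Z_{u,\mu+\varkappa\nu}$ defines a bimodule automorphism of $\cP_\nu$, as well as bimodule isomorphisms $\G_O\to\G_{\tau_+O}$. It agrees with $\tau_+$ on the sector $Wt_\nu W$, so both $\res$ and $\res^\infty$ intertwine it with $\tau_+$. Since $\mu_\pm+\varkappa\nu$ are the weights that Definition \ref{defi:standard} attaches to $\tau_+O$, so do $\iota_!$ and $\iota_*$. The second formula in (2) now follows from \eqref{eq:e0} for small $\theta>0$, and from Lemma \ref{Lem:e}(2) in general.
\end{proof}

\section{The Kazhdan--Lusztig basis}\label{sec:basis}

\subsection{Standard and costandard bases}
Fix a generic $\theta$. For an orbit $O$, put $J=J(\theta)$ and $y=w_0w_J=w(\theta+\pi,\theta)$, and set
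\begin{equation}\label{eq:m}
\sm_O^\theta=e_O^\theta\,T_y^{-1}=T_y^{-1}\,e_O^{\theta+\pi}\in\G_O .
\end{equation}
For $i\in J$ we have $T_i\,\sm_O^\theta=\sm_O^\theta\,T_{i'}$, where $\alpha_{i'}=y\alpha_i$. Let $J'$ be the set of these $i'$.

Each $g\in\mathbb W=\Lambda\rtimes W$ with translation part in $O$ is uniquely $w\,\gamma^\theta y^{-1}\,w'$ with $w\in W^J$ and $w'\in W$. Put $\ell^\theta(g)=\ell(w)+\ell(w')$.

\begin{defi}
The \emph{standard} and \emph{costandard} elements attached to $g$ are
\[
H_g^\theta=\iota_!\bigl(H_w\,\sm_O^\theta\,H_{w'}\bigr),\qquad T_g^\theta=\iota_*\bigl(T_w\,\sm_O^\theta\,T_{w'}\bigr).
\]
\end{defi}

Moving $\Hecke_{J'}$ across $\sm_O^\theta$, we get the same elements if we instead let $w$ run over $W$ and take $w'$ shortest in $W_{J'}w'$. Hence, for $1\leqslant i\leqslant n$ and $\ell^\theta(s_ig)>\ell^\theta(g)$,
\begin{equation}\label{eq:rule}
H_iH_g^\theta=H_{s_ig}^\theta,\qquad T_iT_g^\theta=T_{s_ig}^\theta,
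\end{equation}
and similarly on the right.

Write $g'\prec g$ in two cases: if the orbit of $g'$ has smaller bidegree than that of $g$ in the product order, or if the orbits agree and $\ell^\theta(g')<\ell^\theta(g)$. Each $g$ has finitely many predecessors. By Lemma \ref{Lem:count}, the $H_g^\theta$ form an $\A$-basis of $\HH^0$, and
\begin{equation}\label{eq:R}
T_g^\theta\in H_g^\theta+\sum_{g'\prec g}\A\,H_{g'}^\theta .
\end{equation}
At $v=1$, both elements attached to $g=(\nu,\mu)\,w$ become $q^{\langle\mu,\nu\rangle/2}X^\mu t_\nu w$.

By the Kazhdan--Lusztig basis of $\Hecke_X$ we mean the image under $\varphi^{-1}$ of that of $\Hecke^\vee_Y$. We can now state the main theorem.

\begin{Thm}\label{Thm:main}
Let $\theta$ be generic. We have the following.
\begin{enumerate}
\item For each $g\in\mathbb W$ there is a unique element $C_g$ with
\[
C_g\in H_g^\theta+\sum_{g'}v\Z[v]\,H_{g'}^\theta\qquad\text{and}\qquad C_g\in\sum_{g'}\Z[v^{-1}]\,T_{g'}^\theta .
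\]
The set $\bB^\theta=\{C_g\}$ is an $\A$-basis of $\HH^0$ and an $\R$-basis of $\HH$.
\item The symmetries act by
\[
\varphi(\bB^\theta)=(\bB^\vee)^{-\pi/2-\theta},\qquad\tau_+(\bB^\theta)=\bB^{\tau_+\theta},\qquad T_{w_0}\bB^\theta T_{w_0}^{-1}=\bB^{\theta+\pi}.
\]
\item $\bB^\theta$ contains the Kazhdan--Lusztig basis of $\Hecke_Y$ if $|\theta|<\pi/2$, and that of $\Hecke_X$ if $-\pi<\theta<0$. For any $\theta$ and any modular automorphism $\sigma$, it contains the image under $\sigma$ of the Kazhdan--Lusztig basis of $\Hecke_Y$, conjugated by a power of $T_{w_0}$.
\item If $1\leqslant i\leqslant n$ and $\ell^\theta(s_ig)<\ell^\theta(g)$, then $T_iC_g=vC_g$. The same holds on the right.
\item Let $g$ and $g'$ have translation parts $(\nu,\mu)$ and $(\nu',\mu')$. The coefficients of $C_gC_{g'}$ in the basis $\bB^\theta$ involve only powers $q^k$ with
\[
|k|\leqslant\tfrac12\bigl(|\nu|\,|\mu'|+|\mu|\,|\nu'|\bigr).
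\]
\end{enumerate}
\end{Thm}
\begin{proof}
We prove (1). Suppose that a nonzero element lies in both $\sum v\Z[v]H_{g'}^\theta$ and $\sum\Z[v^{-1}]T_{g'}^\theta$. By \eqref{eq:R}, its coefficient at a maximal index lies in $v\Z[v]\cap\Z[v^{-1}]=0$, which is absurd. This gives uniqueness. For existence, start with $H_g^\theta$ and go down through the $g'\prec g$ in a linear extension of $\prec$. At each $g'$, let $f\in v\Z[v]$ be the part of positive degree of the current coefficient of $T_{g'}^\theta$, and subtract $fH_{g'}^\theta$. The result is $C_g$. It lies in $H_g^\theta+\sum_{g'\prec g}\A H_{g'}^\theta$, so the $C_g$ form a basis.

For (2), it is enough to show that each map matches the standard bases and the costandard bases, with the same bijection of labels. For this we compare the generators \eqref{eq:m}, lifted by $\iota_!$ or $\iota_*$. By Theorem \ref{Thm:duality},
\[
\varphi(\sm_O^\theta)=T_{y^{-1}}^{-1}\,e_{O^\top}^{\pi/2-\theta}=\sm_{O^\top}^{-\pi/2-\theta},\qquad\tau_+(\sm_O^\theta)=\sm_{\tau_+O}^{\tau_+\theta}.
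\]
Since $\varphi$ reverses products, in its case we use the second description of the two bases. Next, $e_O^\theta$ commutes with $T_{w_J}$, so $e_O^{\theta+\pi}=T_{w_0}e_O^\theta T_{w_0}^{-1}$. Conjugation by $T_{w_0}$ acts on $\Hf$ by a diagram automorphism. So it takes $\sm_O^\theta$ to $\sm_O^{\theta+\pi}$ and matches the bases.

We prove (3). The subalgebra $\Hecke_X=\cP_0$ lies in $\HH^0$, and $\res$ and $\res^\infty$ are the identity on it. So for the orbit of $(0,\mu)$, the standard and costandard bimodules are generated by $X^{\mu_+}$ and $X^{\mu_-}$. Apply this to $\HH^\vee$ and use Theorem \ref{Thm:duality}. For the orbit $O$ of $(\nu,0)$, with $\nu$ antidominant, we get
\[
\Delta_O=\Hf\,Y^{w_0\nu}\,\Hf=\bigoplus_{u\in Wt_\nu W}\A H_u,\qquad
\nabla_O=\Hf\,Y^\nu\,\Hf=\bigoplus_{u\in Wt_\nu W}\A T_u .
\]
For $|\theta|<\pi/2$ we have $\gamma^\theta=(\nu,0)$, and $e_O^\theta$ is the class of $Y^\nu$. By \eqref{eq:Ym}, $\sm_O^\theta$ is the common class of $T_m$ and $H_m$. Hence $H_u^\theta=H_u$ and $T_u^\theta=T_u$ for $u\in\tW$. By \eqref{eq:KL}, the Kazhdan--Lusztig elements of $\Hecke_Y$ satisfy the conditions in (1). The remaining claims follow from (2), since modular automorphisms fix $T_{w_0}$ and every generic angle differs from one in $(-\pi/2,\pi/2)$ by a multiple of $\pi$.

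For (4), let $M=\{h\in\HH^0\mid T_ih=vh\}$, and note that $H_i+v=T_i+v^{-1}$. By \eqref{eq:rule}, $M$ has the two bases
\[
(H_i+v)H_{s_ig}^\theta=H_g^\theta+vH_{s_ig}^\theta,\qquad(T_i+v^{-1})T_{s_ig}^\theta=T_g^\theta+v^{-1}T_{s_ig}^\theta,
\]
indexed by the $g$ with $\ell^\theta(s_ig)<\ell^\theta(g)$. They are unitriangular to each other by \eqref{eq:R}. The procedure in the proof of (1), run inside $M$, gives an element satisfying the conditions in (1). By uniqueness it is $C_g$.

For (5), put $h=C_g$ and $h'=C_{g'}$. These lie in $\HH^0\cap F_{|\nu|,|\mu|}$ and $\HH^0\cap F_{|\nu'|,|\mu'|}$. We have $(hh')_u=\sum_{u_1u_2=u}h_{u_1}\,u_1(h'_{u_2})$, and for each nonzero term
\[
|o_u-o_{u_1}|=\tfrac12|u_2(0)|\leqslant\tfrac12|\nu'|,\qquad|u_1^{-1}o_u-o_{u_2}|=\tfrac12|u_1(0)|\leqslant\tfrac12|\nu| .
\]
By Proposition \ref{Prop:max}, both $\ord(hh')$ and $\ord^\infty(hh')$ are at least $-\frac12(|\mu||\nu'|+|\nu||\mu'|)$. Now use Theorem \ref{Thm:form}(2).
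\end{proof}

\begin{Ex}
In type $A_1$, every element of $\Lambda\cong\Z^2$ can be moved to the axis $P^\vee\times0$ by $SL_2(\Z)$. So by (3), $\bB^\theta$ is exactly the union of the Kazhdan--Lusztig bases of the affine Hecke subalgebras, one subalgebra for each rational slope. In higher rank, the pairs $(\nu,\mu)$ with $\nu$ and $\mu$ not proportional give elements lying in none of these subalgebras.
\end{Ex}

\begin{Rem}\label{Rem:theta}
In simply laced type, conjugation by $T_{w_0}^2$ is a modular automorphism \cite[\S3.2.2]{Ch}. It preserves $\Hecke_Y$ and is trivial at $v=1$. If it permuted the Kazhdan--Lusztig basis of $\Hecke_Y$, it would therefore fix $\Hecke_Y$ pointwise. But $T_{w_0}^2$ is not central in $\Hecke_Y$. So no basis of $\HH$ containing that of $\Hecke_Y$ is stable under all modular automorphisms, and one needs a family of bases. The form $\HH^0$ and the bimodules $\Delta_O$, $\nabla_O$ do not depend on $\theta$.
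\end{Rem}

\subsection{Bar involutions}

\begin{Cor}\label{Cor:bar}
Let $\theta$ be generic.
\begin{enumerate}
\item Let $h\mapsto\overline h$ be the semilinear involution of $\HH$ that is the identity on
\[
\sum_g\Z[v]H_g^\theta\ \cap\ \sum_g\Z[v^{-1}]T_g^\theta .
\]
It restricts to the Kazhdan--Lusztig involution on each subalgebra in Theorem \ref{Thm:main}(3). The element $C_g$ is the unique invariant element of $H_g^\theta+\sum_{g'}(v\Z[v]+p\A[p])H_{g'}^\theta$.
\item The semilinear bijection $B:H_g^\theta\mapsto T_g^\theta$ has the same restrictions, and satisfies $B(aha')=\overline a\,B(h)\,\overline{a'}$ for $a,a'\in\Hf$. Its square is locally unipotent, and $B\circ(B^2)^{-1/2}$ is an involution of $\HH[\frac12]$ with the same two properties.
\end{enumerate}
All of these maps are intertwined by the symmetries in Theorem \ref{Thm:main}(2).
\end{Cor}
\begin{proof}
By the uniqueness argument in Theorem \ref{Thm:main}(1), the intersection in (1) is $\bigoplus_g\Z C_g$. So the involution exists, is unique, and fixes each $C_g$. The characterization of $C_g$ holds because $v\Z[v]+p\A[p]$ contains no nonzero invariant element.

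The identity for $B(aha')$ follows from \eqref{eq:rule} and its right-hand version. By \eqref{eq:R}, $B^2$ is $\R$-linear and unitriangular. So the binomial series, which has coefficients in $\Z[\frac12]$, defines $(B^2)^{-1/2}$. This operator commutes with $B$ and with $\Hf$, and it is the identity on the affine Hecke subalgebras. The last claim follows from the proof of Theorem \ref{Thm:main}(2).
\end{proof}

\begin{Rem}
All our constructions respect the grading of $\HH$ by the classes of $\nu$ and $\mu$ modulo the coroot and root lattices. So the double affine Hecke algebra attached to any pair of intermediate lattices is spanned over $\R$ by a subset of $\bB^\theta$. This includes the algebra of \cite{DLM}, after extending scalars to $\R$. The bar operation of \cite{DLM} fixes $q$ and is multiplicative, at the price of a localization. Those of Corollary \ref{Cor:bar} act on $\HH$ itself. At $v=1$ they fix each $X^\mu$ and $Y^\nu$ while inverting $q$, so they are not ring homomorphisms.
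\end{Rem}

\end{document}
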